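\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=28mm]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\Nram}{N_{\operatorname{ram}\pi}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
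\DeclareMathOperator{\Res}{Res}

\title[Hyperbolicity in Albanese codimension one]{Hyperbolicity of quasi-projective varieties of Albanese codimension one: the case of a simple abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cadorel, Deng and Yamanoi proved a big Picard theorem for varieties of log general type which map generically finitely to a semi-abelian variety. We show that the map may have one-dimensional fibers if its target is a simple abelian variety. The extension theorem follows from a second main theorem, truncated at level one, for ramified coverings of the punctured disc. We deduce the generalized Green--Griffiths--Lang conjecture for these varieties, in every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The conjecture and the Albanese dimension}
Let $X$ be a smooth complex quasi-projective variety. Following \cite{CDY25}, we write $\Sp_{\rm alg}(X)$, $\Sp_{\rm p}(X)$, $\Sp_{\rm h}(X)$ and $\Sp_{\rm sab}(X)$ for the Zariski closures of the loci swept out by, respectively: positive-dimensional subvarieties which are not of log general type; punctured discs with an essential singularity; non-constant entire curves; and non-constant rational maps from semi-abelian varieties which are regular in codimension one.

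\begin{conj}[Generalized Green--Griffiths--Lang]\label{conj}
Each of these four sets is a proper subset of $X$ if and only if $X$ is of log general type.
\end{conj}

The results closest to ours are the following.
\begin{itemize}
\item Kawamata \cite{Kaw81} and Yamanoi \cite{Yam15} treated projective varieties of maximal Albanese dimension.
\item Cadorel, Deng and Yamanoi \cite{CDY25} proved the conjecture when there is a morphism $a$ from $X$ to a semi-abelian variety with $\dim a(X)=\dim X$.
\item Guo, Hou and Xie \cite{GHX26a} recently proved algebraic degeneracy of entire curves, a big Picard theorem and a weak second main theorem for all surfaces of log general type. They obtained the sharp second main theorem for entire curves on surfaces in \cite{GHX26b}.
\end{itemize}
We study the case $\dim a(X)=\dim X-1$, in arbitrary dimension. Here the one-forms coming from the target give no control along the fibers of $a$.

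\subsection{Main results}
Let $\pi:Y\to\bC_{>\delta}=\{|z|>\delta\}$ be a proper surjective holomorphic map from a connected Riemann surface. The notation of Nevanlinna theory is recalled in \S\ref{sec:nev}. We say that $f:Y\to X$ \emph{extends over $\infty$} if $\pi$ extends to a finite covering $\overline Y\to\bC_{>\delta}\cup\{\infty\}$ and $f$ extends to a holomorphic map from $\overline Y$ to a projective compactification of $X$.

The main theorem of \cite{CDY25} concerns $X$ of log general type with $\dim a(X)=\dim X$. It provides a proper Zariski closed subset such that every $f$ not contained in it and satisfying
\begin{equation}\label{eq:small}
\Nram(r)=O(\log r)+o(T_f(r))\ \|
\end{equation}
extends over $\infty$. We prove the following.

\begin{thmx}\label{thmA}
Let $X$ be a smooth quasi-projective variety of log general type, with a smooth projective compactification $\overline X=X\sqcup\partial X$. Suppose that there is a morphism $a:X\to A$ to a simple abelian variety with
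\[
\dim a(X)\ge\dim X-1 .
\]
Then there are a Zariski closed set $\Xi$, with $\partial X\subset\Xi\subsetneq\overline X$, and a constant $C>0$ such that
\begin{equation}\label{eq:smt}
T_f(r)\le C\bigl(\Nram(r)+\overline N_f(r,\partial X)\bigr)+O(\log r)\ \|
\end{equation}
for every $\pi:Y\to\bC_{>\delta}$ and every holomorphic map $f:Y\to\overline X$ with $f(Y)\not\subset\Xi$. In particular, if moreover $f(Y)\subset X$ and \eqref{eq:small} holds, then $f$ extends over $\infty$.
\end{thmx}

No condition is imposed on the singular fibers of $a$. By \eqref{eq:smt}, the term $o(T_f(r))$ in \eqref{eq:small} may be replaced by $cT_f(r)$ for any $c<1/C$.

For instance, $X$ may be any smooth ample hypersurface of $A\times\bP^2$ of degree at least $4$ on $\bP^2$. It may also be the complement of any smooth ample divisor of $A\times\bP^1$ of degree at least $3$ on $\bP^1$. In both cases the quasi-Albanese variety is $A$, so \cite{CDY25} does not apply. For surfaces, the statement on punctured discs is contained in \cite{GHX26a}. To our knowledge, even the degeneracy of entire curves is new when $\dim X\ge3$ and $\dim a(X)=\dim X-1$.

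Theorem \ref{thmA} can be combined with the relative theorem of \cite{CDY25}. The outcome contains \cite[Theorem A]{CDY25} as the case in which $Z$ is a point.

\begin{thmx}\label{thmB}
Let $G$ be a semi-abelian variety, and let $Z$ be a point or a variety satisfying the hypotheses of Theorem \ref{thmA}. Let $X$ be smooth, quasi-projective and of log general type, with a morphism $X\to G\times Z$ which is generically finite onto its image and dominates $Z$. Then there is a Zariski closed set $\Xi\subsetneq X$ such that every $f:Y\to X$ satisfying $f(Y)\not\subset\Xi$ and \eqref{eq:small} extends over $\infty$.
\end{thmx}

\begin{thmx}\label{thmC}
Conjecture \ref{conj} holds for every smooth quasi-projective variety $X$ with a morphism $a$ to a simple abelian variety such that $\dim a(X)\ge\dim X-1$.
\end{thmx}

One would like to have Theorem \ref{thmA} for every semi-abelian variety $A$. We do not prove this. Remark \ref{rem:open} explains what is missing.

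The proof runs as follows. If \eqref{eq:smt} fails, then $a\circ f$ is nearly linear on large discs, and limits of such discs form a compact space of entire curves lying over lines of $A$. We show that each minimal subset of this space lies in a divisor birational to an abelian variety. These divisors are negative in a suitable sense, and this forces \emph{all} limit curves to lie in finitely many of them. The same negativity then contradicts Jensen's formula for $f$.

Several ideas are borrowed. The construction of a differential equation follows Green--Griffiths \cite{GG80} and Demailly \cite{Dem11}. The use of the normal bundle of the resulting foliation goes back to McQuillan \cite{McQ98} and Brunella \cite{Bru99}. Limits of discs and the transverse behavior of a foliation on a jet space are also central to \cite{GHX26a}, whose results we do not use. Lemma \ref{lem:pot} is a rescaling argument in the manner of Eremenko--Sodin \cite{ES92}, and Lemma \ref{lem:flat} adapts Ahlfors' proof of Bloch's theorem \cite{Ahl38}.

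Section \ref{sec:fam} contains the algebro-geometric preliminaries, and Theorems \ref{thmB} and \ref{thmC} are deduced from Theorem \ref{thmA} in \S\ref{sec:ded}. Section \ref{sec:nev} collects estimates from Nevanlinna theory. The limit curves are constructed in \S\ref{sec:lim} and studied in \S\S\ref{sec:min}--\ref{sec:neg}. Theorem \ref{thmA} is proved in \S\ref{sec:proof}.

\section{Families of hyperbolic curves over a simple abelian variety}\label{sec:fam}

From now on $A$ is a simple abelian variety of dimension $N\ge1$. Thus every non-trivial one-parameter subgroup is Zariski dense. Every nef $\mathbb Q$-divisor which is not numerically trivial is ample, and in particular so is every non-zero effective divisor.

\begin{lem}\label{lem:etale}
Let $Z$ be a projective variety with a morphism to $A$ which is generically finite onto its image. If $Z$ contains a non-constant Zariski dense entire curve, then $Z\to A$ is birational to an isogeny $A'\to A$.
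\end{lem}

\begin{proof}
By \cite[Theorem C]{CDY25}, $Z$ is not of general type. Let $Z'$ be the normalization of its image in $\bC(Z)$. By \cite[Theorem 13]{Kaw81}, an \'etale cover of $Z'$ is the product of a variety of general type and an \'etale cover of an abelian subvariety $B\subset A$. Here $B\neq0$, so $B=A$ and $\kappa(Z')=0$. Hence $Z'\to A$ is \'etale \cite[Theorem 4]{Kaw81}.
\end{proof}

\begin{thm}[Kawamata \cite{Kaw78}]\label{thm:add}
Let $U\to T$ be a dominant morphism of smooth varieties whose general fiber $F$ is an irreducible curve. Then $\bar\kappa(U)\ge\bar\kappa(F)+\bar\kappa(T)$.
\end{thm}

We also need two known facts on stable pointed curves. The Poincar\'e metric of curvature $-1$ on a hyperbolic Riemann surface $S$ is denoted by $\rho_S$, and its area form by $\rho_S^2$.

\begin{thm}\label{thm:moduli}
Let $\overline M$ be a coarse moduli space of stable pointed curves, some of the markings being possibly unordered. Let $\omega_{\overline M}$ be the restriction of a Fubini--Study form.
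\begin{enumerate}[label=\rm(\roman*)]
\item There is $C>0$ such that $\mu^*\omega_{\overline M}\le C\rho_S^2$ for the classifying map $\mu:S\to\overline M$ of every holomorphic family of smooth pointed curves over a hyperbolic surface $S$.
\item In a family of stable pointed curves over a projective curve, the cotangent line at a marking has non-negative degree. The degree is positive if the family is generically smooth and not isotrivial.
\end{enumerate}
\end{thm}

For (i), the Kobayashi metric of Teichm\"uller space is the Teichm\"uller metric \cite{Roy71}. This dominates a multiple of the Weil--Petersson metric, which in turn dominates a multiple of any smooth form on the Deligne--Mumford orbifold \cite{Mas76,Wol03}. For (ii), which goes back to Arakelov, see \cite[\S4]{Kee99}.

\subsection*{The model $V$}
Let $a:X\to A$ be as in Theorem \ref{thmA}, with $\dim a(X)=\dim X-1$. Factor $a$ as $X\to W\to A$, where $W$ is normal and finite over $A$, and $X\to W$ is dominant with connected general fiber. This fiber is a hyperbolic curve, since $X$ is of log general type. If $W\to A$ is \'etale, we replace $A$ by $W$.

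Choose a non-zero reduced divisor $D\subset A$, not containing $a(X)$, with the following property. The part $W^\circ$ of $W$ over $A\setminus D$ is smooth, and
\[
X^\circ:=a^{-1}(A\setminus D)=\cX\setminus\cP,
\]
where $\cX\to W^\circ$ is a smooth proper family of curves and $\cP$ is finite \'etale over $W^\circ$. Regarding a point of $\cX$ as an additional marking on its fiber, we obtain a classifying morphism $\cX\to\overline M$. The induced map $\cX\to(A\setminus D)\times\overline M$ is finite.

Let $V$ be the normalization in $\bC(X)$ of the closure of its image in $A\times\overline M$. Then $V$ is finite over $A\times\overline M$, and it coincides with $\cX$ over $A\setminus D$. We again write $a:V\to A$. Pull back a Fubini--Study bundle from $A\times\overline M$, of degree so high that the result $\cO_V(1)$ is very ample. We denote its norm by $\|\cdot\|$ and its curvature by $\Theta$.

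\begin{dfn}
A \emph{special divisor} of $V$ is the closure of the image of a rational map $A'\dashrightarrow V$ which lifts an isogeny $A'\to A$. Let $\Sigma$ be a finite union of special divisors. A \emph{potential} of $\Sigma$ is a function $u=\frac12\log\sum\|P_j\|^2\le0$, where the $P_j\in H^0(V,\cO_V(m))$ generate the reduced ideal of $\Sigma$.
\end{dfn}

\section{Proof of Theorems \ref{thmB} and \ref{thmC} from Theorem \ref{thmA}}\label{sec:ded}

\begin{proof}[Proof of Theorem \ref{thmB}]
We use \cite[Theorem 11.7]{CDY25}. It applies to a smooth $X$ of log general type with a morphism to $G\times S$ which is generically finite onto its image, where $S$ is projective. It gives a Zariski closed set $\Xi'\subsetneq X$ such that $f:Y\to X$ extends over $\infty$ whenever $f(Y)\not\subset\Xi'$, \eqref{eq:small} holds, and $T_{f_S}(r)=O(\log r)+o(T_f(r))\ \|$. Take $S=\overline Z$. By \eqref{eq:smt}, the last condition follows from \eqref{eq:small}, unless $f$ lies in the preimage of the exceptional set of $Z$. We add this preimage to $\Xi'$.
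\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
If $X$ is of log general type, then $\Sp_{\rm p}(X)\ne X$ by Theorem \ref{thmA}. We have $\Sp_{\rm sab}\subset\Sp_{\rm h}\subset\Sp_{\rm p}$ by \cite[Lemma 3.1]{CDY25}. If $\Sp_{\rm alg}(X)\ne X$, then $X$ is clearly of log general type. So it suffices to show that $\Sp_{\rm alg}(X)\subset E:=\Sp_{\rm sab}(X)\cup E_0$, where $E_0\subsetneq X$ is the closed set along which the fibers of $a$ have dimension at least two.

Let $U$ be a resolution of a closed subvariety not contained in $E$. If $U$ is generically finite over its image in $A$, then $\bar\kappa(U)\ge0$. Otherwise the components of its general fibers are curves not contained in $\Sp_{\rm sab}(X)$. They are hyperbolic, so $\bar\kappa(U)\ge1$ by Theorem \ref{thm:add}.

Suppose that $U$ is not of log general type. A very general fiber $F$ of its logarithmic Iitaka fibration has $\dim F>0$ and $\bar\kappa(F)=0$, and it does not lie over $E$. By the previous paragraph, $F$ is generically finite over its image in $A$. Then $\Sp_{\rm sab}(F)=F$ by \cite[Lemma 2.6]{CDY25}, a contradiction.
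\end{proof}

\section{Some estimates in Nevanlinna theory}\label{sec:nev}

We normalize $dd^c$ by $dd^c\log|z|=\delta_0$, and write $\bD_R=\{|z|<R\}$. Put $Y(t)=\{2\delta<|\pi|<t\}$. For a locally finite measure $\nu$ on $Y$, set
\[
T(r,\nu)=\frac1{\deg\pi}\int_{2\delta}^r\nu(Y(t))\,\frac{dt}t .
\]
Let $[E]$ be the counting measure of a closed discrete set $E$. Then $\overline N_f(r,\partial X)=T(r,[f^{-1}\partial X])$, and $T_f(r)=T(r,f^*\omega)$ for a fixed Fubini--Study form $\omega$ on $\overline X$. The function $\Nram(r)$ is obtained in the same way from the ramification divisor. The sign $\|$ means that a set of radii of finite measure is excluded. Constants implicit in $O(\cdot)$ may depend on $f$ and $\pi$.

For a conformal pseudometric $\lambda$ on $Y$, we write $\lambda^2$ for its area measure. The current $dd^c\log\lambda$ is computed in local coordinates of $Y$.

\begin{lem}\label{lem:curv}
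Suppose that $\log\lambda$ is locally a difference of subharmonic functions and that $\lambda^2$ is locally finite. Then
\[
T(r,dd^c\log\lambda)\le\Nram(r)+O(\log^+T(r,\lambda^2)+\log r)\ \| .
\]
\end{lem}

\begin{proof}
Write $\lambda=e^\varphi|d\pi|$. By Jensen's formula, the left side is $\Nram(r)+O(\log r)$ plus the mean of $\varphi$ over $|\pi|=r$. By concavity, this mean is at most $\frac12\log\bigl(\frac1{2\pi r}\frac d{dr}(r\frac d{dr}T(r,\lambda^2))\bigr)$. Apply Borel's growth lemma twice.
\end{proof}

Fix a holomorphic one-form $\eta\not\equiv0$ on $Y$, a closed discrete set $E\subset Y$, and $L>0$. We call $x\in Y$ \emph{flat} if there is a holomorphic map $\iota_x:\bD_{2L}\to Y\setminus E$ with $\iota_x(0)=x$ and $\iota_x^*\eta=d\zeta$. Let $Y_{\rm fl}$ be the set of flat points, and let $l(t)$ be the length of $\partial Y(t)$ for $|\eta|$.

\begin{lem}\label{lem:flat}
Write $S(r)=O(\log^+T(r,|\eta|^2)+\log r)$.
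\begin{enumerate}[label=\rm(\roman*)]
\item $T(r,\mathbf 1_{Y\setminus Y_{\rm fl}}|\eta|^2)\le32\pi L^2\bigl(\Nram(r)+T(r,[E])\bigr)+S(r)\ \|$.
\item For every $\varepsilon>0$, we have $\int_{2\delta}^rl(t)\,dt/t\le\varepsilon T(r,|\eta|^2)+S(r)\ \|$.
\item For a positive measure $\tau$ on $Y$ and a Borel function $\varphi\ge0$ on $\bD_{2L}$,
\[
\int_{x\in Y_{\rm fl}}\Bigl(\int\varphi\,d\iota_x^*\tau\Bigr)|\eta|^2\le\tau(Y)\int\varphi\,|d\zeta|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $P=E\cup\{\eta=0\}$. Lemma \ref{lem:curv} for $|\eta|$ gives $T(r,[P])\le T(r,[E])+\Nram(r)+S(r)\ \|$. For $x\notin P$, let $d(x)\le2L$ be the largest radius on which $\iota_x$ exists. This function is continuous, and it equals $|\int_p^x\eta|$ near $p\in P$. Put
\[
\lambda=\frac{|\eta|}{d\log(2eL/d)},\qquad
\tau=\frac1{2\pi}\mathbf 1_{\{d<2L\}}\lambda^2\ \ge\ \frac1{8\pi L^2}\mathbf 1_{\{d<2L\}}|\eta|^2 .
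\]
The denominator of $\lambda$ is an increasing function of $d\in(0,2L]$.

If $d(x)<2L$, then $\iota_x$ cannot be continued across some point $\zeta_0$ with $|\zeta_0|=d(x)$. Hence $d(\iota_x(\zeta))\le|\zeta-\zeta_0|$. So $\lambda$ is supported from below at $x$ by the Poincar\'e metric of the punctured disc $0<|\zeta-\zeta_0|<2eL$. If $d(x)=2L$, it is supported from below by $|\eta|/2L$. At the points of $P$ it has cusps. Therefore $dd^c\log\lambda\ge\tau-[P]$. Since $\lambda^2\le2\pi\tau+|\eta|^2/4L^2$, Lemma \ref{lem:curv} gives $\frac12T(r,\tau)\le T(r,[P])+\Nram(r)+S(r)\ \|$. This proves (i).

(ii) Put $b(t)=1+\int_{Y(t)}|\eta|^2$. The inner boundary of $Y(t)$ has constant length. By the Cauchy--Schwarz inequality, the outer one has length $O(\sqrt{tb'(t)})$, and
\[
\int_{2\delta}^r\sqrt{tb'}\,\frac{dt}t\le\Bigl(\int_{2\delta}^rb\,\frac{dt}t\Bigr)^{1/2}(\log b(r))^{1/2}.
\]
Borel's lemma gives $\log b(r)=S(r)\ \|$.

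(iii) The map $(x,\zeta)\mapsto(\iota_x(\zeta),\zeta)$ is injective, because $x$ is recovered by following a straight segment backwards. In flat coordinates it is $(x,\zeta)\mapsto(x+\zeta,\zeta)$. Apply Fubini's theorem.
\end{proof}

\subsection*{Convention and notation}
Let $s_D$ be a section defining $D$. Choose a metric with $\|s_D\|\le1$ whose curvature $\omega_A$ is translation invariant. A \emph{line} is a map $\ell(z)=a_0+\exp(zv)$ to $A$ with $\ell^*\omega_A=|dz|^2$. We norm $\operatorname{Lie}A$ so that this means $|v|=1$. Lines form a compact space, on which $\bC$ acts by translation of the variable. We fix a smooth radial function $\chi\ge0$ with support in $\bD_1$ and integral one, and put $\chi_R(z)=R^{-2}\chi(z/R)$.

\section{Limits of nearly linear discs}\label{sec:lim}

\begin{lem}\label{lem:line}
Let $\varphi=\frac12\log\sum\|s_j\|^2$, where the $s_j$ are sections of a Hermitian line bundle on $A$, not all zero. The $L^1$ norm of $\varphi\circ\ell$ and the total variation of $dd^c(\varphi\circ\ell)$ on $\bD_1$ are bounded independently of the line $\ell$. In particular $\int\chi_R\,dd^c(\varphi\circ\ell)=O(R^{-2})$, uniformly in $\ell$.
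\end{lem}

\begin{proof}
Every line is Zariski dense, so $\ell\mapsto\varphi\circ\ell$ is a continuous map from a compact space to $L^1_{\rm loc}(\bC)$. The Laplacians are uniformly bounded below, so testing against a cut-off function bounds their mass. For the last assertion, integrate by parts and cover $\bD_R$ by $O(R^2)$ unit discs.
\end{proof}

Given a reduced divisor $D'\subset A$ and a Zariski closed set $J\subset A$ of codimension at least two, call $p\in\bC$ \emph{exceptional} for $\ell$ if $\ell(p)\in J$ or $\ord_p\ell^*D'\ge2$.

\begin{lem}\label{lem:exc}
For every invariant probability measure on the space of lines, almost every line has no exceptional point. Moreover, the points of $\bD_R$ within distance one of an exceptional point form a set of area $o(R^2)$, uniformly in $\ell$.
\end{lem}

\begin{proof}
For a Zariski dense entire curve $g$ in $A$ and every $\varepsilon>0$, both $N_g^{(1)}(r,J)$ and $N_g(r,D')-N_g^{(1)}(r,D')$ are at most $\varepsilon T_g(r)\ \|$ \cite{Yam04,NWY08}. So each line has $o(R^2)$ exceptional points in $\bD_R$. Let $\mathcal E$ be the closed set of lines with an exceptional point in $\overline{\bD}_1$. Every orbit meets $\mathcal E$ with density zero. By dominated convergence, $\mathcal E$ is a null set for every invariant measure. This gives the first assertion. If the second failed, a weak limit of averages of orbits over large discs would be an invariant measure giving positive mass to $\mathcal E$.
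\end{proof}

\begin{lem}\label{lem:schwarz}
There is $C>0$ such that $h^*\Theta+(a\circ h)^*\omega_A\le C\rho_S^2$ for every holomorphic map $h:S\to X^\circ$ from a hyperbolic surface.
\end{lem}

\begin{proof}
By Theorem \ref{thm:moduli}(i), it suffices to bound the derivative at the center of discs in $A\setminus D$. If there were no bound, Brody's lemma and Liouville's theorem would give a line which, by Hurwitz's theorem, lies in $D$ or misses $D$. The first is impossible by Zariski density. The second is impossible because $\int\chi_R\,\ell^*D=1+O(R^{-2})$ by Lemma \ref{lem:line}.
\end{proof}

Embed $V$ by $\cO_V(1)$. Consider holomorphic maps $h_i:\bD_{R_i}\to V$, with $R_i\to\infty$, whose areas are bounded on each fixed disc. On such a disc, choose reduced homogeneous coordinates $F_i$ of $h_i$ so that $\log|F_i|$ is the Green potential of its Riesz measure. Then $|F_i|\le1$, and $\log|F_i|$ is bounded in $L^1$. By Montel's theorem and a diagonal argument, we obtain a subsequence and a holomorphic map $h:\bC\to V$ such that, on each disc, $F_i$ tends to a representation of $h$ which is not identically zero.

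This representation need not be reduced. Its common zeros are the atoms of the limit of the area measures, and elsewhere $h_i\to h$ locally uniformly. If $P$ is a section of $\cO_V(m)$ with $P\circ h\not\equiv0$, then $\log\|P\circ h_i\|\to\log\|P\circ h\|$ in $L^1_{\rm loc}$. Below, convergence of such maps means convergence in measure on compact sets, and we freely pass to subsequences as just described.

\begin{dfn}
A sequence of holomorphic maps $h_i:\bD_{R_i}\to X$ is \emph{straight} if $R_i\to\infty$ and $a\circ h_i$ converges locally uniformly to a line $\ell$.
\end{dfn}

For large $i$ the image of $h_i$ meets $X^\circ$, so we may regard $h_i$ as a map to $V$. If a straight sequence exists, then $W=A$. Indeed, its projections to $W$ are equicontinuous because $W\to A$ is finite. A limit is Zariski dense in $W$, and Lemma \ref{lem:etale} applies. \emph{We assume $W=A$ until the end of \S\ref{sec:neg}.}

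\begin{lem}\label{lem:area}
There is $C>0$ such that, for every straight sequence and every disc of radius one, the upper limit of the areas of $h_i$ on that disc is at most $C$. This holds both for $\Theta$ and for the Fubini--Study form of $V$. If $h_i\to h$, the convergence is uniform near every point $p$ with $\ord_p\ell^*D\le1$.
\end{lem}

\begin{proof}
We may center the disc at $0$. By Lemma \ref{lem:line}, for large $i$ the set $P_i=(a\circ h_i)^{-1}D\cap\bD_5$ has cardinality bounded by a constant independent of the sequence. Let $\rho_i$ be the Poincar\'e density of $\bD_5\setminus P_i$. On $\bD_4$ we have
\[
2/5\le\rho_i(z)\le2/\min(1,\operatorname{dist}(z,P_i)),\qquad dd^c\log\rho_i=\rho_i^2/2\pi-[P_i].
\]
So $\log\rho_i$ is bounded in $L^1(\bD_4)$, and hence $\int_{\bD_3}\rho_i^2$ is bounded. Lemma \ref{lem:schwarz} now bounds the $\Theta$-area of $\bD_3$. The Fubini--Study form differs from $\Theta$ by $dd^c$ of a bounded function, so the other area is bounded on $\bD_1$.

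If $\ord_p\ell^*D\le1$, a fixed disc around $p$ contains at most one point of $(a\circ h_i)^{-1}D$. Comparison with a once-punctured disc shows that the $\Theta$-area does not concentrate at $p$. So the maps to $A\times\overline M$ converge uniformly near $p$. Since $V$ is finite over this space, so do the $h_i$.
\end{proof}

Let $\cS$ be the set of limits $h:\bC\to V$ of straight sequences. It is invariant under translations. By Lemma \ref{lem:area} and a diagonal argument, it is a compact metrizable space.

\section{Minimal sets of limit curves}\label{sec:min}

\begin{prop}\label{prop:min}
Let $\cM\subset\cS$ be a minimal non-empty closed invariant subset. Then the curves of $\cM$ lie in a special divisor.
\end{prop}

\begin{proof}
Each curve of $\cM$ is a limit of translates of any other. So they all have the same direction $v\in\operatorname{Lie}A$ and the same Zariski closure, which dominates $A$. If this closure is not $V$, it is a special divisor by Lemma \ref{lem:etale}. We assume that it is $V$ and derive a contradiction. Put $n=\dim V=N+1$.

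\smallskip
\textbf{Step 1.} \emph{Degrees along $\cM$.}
For $h\in\cM$, let $\mathbb K$ be the field of meromorphic functions generated by $h^*\bC(V)$ and all derivatives, with derivation $\partial=d/dz$. The curves of $\cM$ satisfy the same algebraic differential equations, so we may identify these fields for all $h$. An element $g\in\mathbb K^*$ is a quotient of two differential polynomials in the homogeneous coordinates, neither of which vanishes identically on any curve of $\cM$. Compactness, Hurwitz's theorem and the maximum principle give the following bounds, uniformly for $h\in\cM$:
\begin{enumerate}[label=(\alph*)]
\item on every unit disc, the number of zeros and poles of $g$ (with multiplicity) and the $L^1$ norm of $\log|g|$ are bounded;
\item for each $\varepsilon>0$, $|g|$ is bounded at distance at least $\varepsilon$ from its poles.
\end{enumerate}

Fix an invariant probability measure on $\cM$. Let $\mathcal L$ be a line bundle on a smooth projective model of $V$, and $s$ a non-zero rational section. Define $\deg\mathcal L$ as the expected mass of the divisor $h^*\operatorname{div}s$ per unit area. This is finite by (a). It does not depend on $s$, since (a) gives $\int\chi_R\,dd^c\log|g|=O(R^{-2})$ for every $g\in\mathbb K^*$. By (b), a non-constant $g$ has a pole on every curve of $\cM$. Hence $\deg\mathcal L>0$ whenever $h^0(\mathcal L)\ge2$.

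\smallskip
\textbf{Step 2.} \emph{A model with positive canonical degree.}
Let $Z_0\to V$ be a resolution which is an isomorphism over $A\setminus D$, and let $\cP_0$ be the closure of $\cP$. By Lemma \ref{lem:area} and Hurwitz's theorem, the curves of $\cM$ meet $\cP_0$ only over $D$. By (a), the multiplicities are at most some $m_0$.

Principalize the ideal $\cO(-\cP_0)+\cO(-m_0a^*D)$ by a modification $Z\to Z_0$ which is an isomorphism over $A\setminus D$. We may assume that $Z$ and the closure $\cP_Z$ of $\cP$ are smooth. The ideal becomes $\cO(-E_Z)$. The pull-back of $\cP_0$ contains $E_Z+\cP_Z$, while $h^*E_Z=h^*\cP_0$. So the curves miss $\cP_Z$. By Theorem \ref{thm:add} we have $\bar\kappa(Z\setminus\cP_Z)\ge1$. Therefore
\begin{equation}\label{eq:pos}
\deg K_Z=\deg(K_Z+\cP_Z)>0 .
\end{equation}

Almost every $h$ lies in the locus $Z^{\rm sm}$ where $a:Z\to A$ is smooth. To see this, apply generic smoothness to a stratification of $a^{-1}D$. We get a set $J$ of codimension at least two in $A$ such that the image of $da$ contains the tangent space of $D$ at all points over $D\setminus J$. At $h(p)$ this image also contains $v$. So $a$ is smooth at $h(p)$ unless $p$ is exceptional for $(D,J)$, and Lemma \ref{lem:exc} applies.

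\smallskip
\textbf{Step 3.} \emph{The field $\mathbb K$ has finite transcendence degree.}
Let $Z'\to Z$ be a smooth modification which is an isomorphism over $Z^{\rm sm}$ and such that $B_0=Z'\setminus Z^{\rm sm}$ is a divisor. Then $\deg B_0=0$. Let $\cK$ be the pull-back of $K_Z$. On $Z^{\rm sm}$ it is the relative cotangent bundle.

Cover $Z'$ by finitely many affine open sets $U$ which trivialize $\cK$ and $\cO(B_0)$. On the affine set $U\setminus B_0$, the field $v$ lifts to a regular vector field $\delta_U$, and the trivialization of $\cK$ gives a vertical generator $\theta_U$. On $\bC(Z)$ we have $\partial=\delta_U+w_U\theta_U$ with $w_U\in\mathbb K$. Choose a multiple $B$ of $B_0$, with local equations $b_U$, such that $b_U\delta_U$ and $b_U\theta_U$ are regular on $U$ and $b_U(\delta_U-\delta_{U'})/\theta_U$ is regular on $U\cap U'$. Put
\[
W_1=b_Uw_U,\qquad W_{j+1}=b_U^2\,\partial W_j ,
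\]
and give $W_j$ the weight $j$. These functions are holomorphic wherever $h$ lies in $U\setminus B_0$. If one of them is algebraic over the field generated by $\bC(Z)$ and its predecessors, so are all later ones, and we are done. Suppose therefore that they are algebraically independent over $\bC(Z)$.

The derivation $b_U^2\partial$ acts on $\cO_U$ as $b_U^2\delta_U+W_1b_U\theta_U$. By induction, a change of chart multiplies $W_j$ by a unit and adds a polynomial in $W_1,\dots,W_{j-1}$ of weight at most $j$ with regular coefficients. The unit is the one relating the local generators of $\cK-(2j-1)B$. Hence the polynomials in $W_1,\dots,W_l$ of weight at most $m$ form a vector bundle $\mathcal R$ on $Z'$. It has a filtration with graded pieces
\[
|\alpha|(\cK+B)-2\|\alpha\|B,\qquad
\alpha\in\mathbb Z_{\ge0}^l,\quad|\alpha|=\textstyle\sum\alpha_j,\quad\|\alpha\|=\sum j\alpha_j\le m .
\]
Let $H$ be ample and $0<\varepsilon<1$. Put $\gamma_l=\frac1{l+1}\sum_{j=1}^l\frac1j$ and $\lambda=\lfloor m\gamma_l\rfloor$, and set
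\[
\mathcal N=\lfloor\varepsilon\lambda\rfloor H-\lambda(\cK+B)+2mB .
\]
The graded pieces of $\mathcal R\otimes\mathcal N$ are
\[
\mathcal N_\alpha=\lfloor\varepsilon\lambda\rfloor H+(|\alpha|-\lambda)(\cK+B)+2(m-\|\alpha\|)B .
\]
Put $e_\alpha=\bigl||\alpha|-\lambda\bigr|+m-\|\alpha\|$. Consider a combination of finitely many fixed line bundles with coefficients of size $O(M)$. Adding one of these bundles changes each $h^i$ by $O(M^{n-1})$, as one sees by restricting to very ample divisors (cf. \cite{Kur06}). Since $h^0-h^1$ is superadditive in short exact sequences, we get
\begin{equation}\label{eq:h0}
h^0(\mathcal R\otimes\mathcal N)\ge\sum_\alpha(h^0-h^1)(\mathcal N_\alpha)
\ge\sum_\alpha\Bigl(\frac{\varepsilon^nH^n}{n!}\lambda^n-o(\lambda^n)-Ce_\alpha(\lambda+e_\alpha)^{n-1}\Bigr),
\end{equation}
where $C$ does not depend on $l$ or $m$.

As $m\to\infty$, the points $(x_0,\dots,x_l)$ with $x_j=j\alpha_j/m$ and $x_0=1-\|\alpha\|/m$ equidistribute in the standard simplex. We have $|\alpha|/m-\gamma_l=\sum c_jx_j$, where $c_0=-\gamma_l$ and $c_j=1/j-\gamma_l$. Note that $\sum c_j=0$ and $\sum c_j^2<2$. A uniform point of the simplex is $(X_j/S)_j$, where the $X_j$ are independent exponential variables of mean one, and their sum $S$ is independent of this point. For $1\le p\le n$, Rosenthal's moment inequality gives
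\[
\mathbb E\Bigl|\sum c_jx_j\Bigr|^p=\frac{\mathbb E|\sum c_j(X_j-1)|^p}{\mathbb ES^p}=O(l^{-p}),
\qquad \mathbb E\,x_0^p=O(l^{-p}).
\]
So the limit of the average of $(e_\alpha/\lambda)^p$ is $O((\log l)^{-p})$. Thus \eqref{eq:h0} is positive when $l$ is large and $m\gg l$.

By algebraic independence, a non-zero section of $\mathcal R\otimes\mathcal N$ gives a non-zero section of $h^*\mathcal N$. It is holomorphic for almost every $h$, and it is the product of a rational section of $\mathcal N$ with an element of $\mathbb K^*$. Hence $\deg\mathcal N\ge0$, which gives $\deg K_Z\le\varepsilon\deg H$. For small $\varepsilon$ this contradicts \eqref{eq:pos}.

\smallskip
\textbf{Step 4.} \emph{Laurent expansions depend on many parameters.}
Choose $y\in\bC(Z)$ transcendental over $\bC(A)$. By Step 3, it satisfies an algebraic differential equation. Let $k\subset\bC$ be a countable algebraically closed field over which $a:Z\to A$, $v$, $y$ and this equation are defined. The differential field $K$ generated by $k(Z)$ is finitely generated over $k$. Put $e=\trdeg_kK=N+q$, where $q\ge1$.

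For $h\in\cM$ and $p\in\bC$, expansion in $t=z-p$ embeds $K$ in $F((t))$, where $F\subset\bC$ is the field generated over $k$ by all coefficients. The next claim is proved with an auxiliary polynomial, in the spirit of \cite[Lemma 12.2]{CDY25}.

\begin{claim}\label{claim:param}
For almost every $h$, we have $\trdeg_kF\ge e-1$ at every point $p$.
\end{claim}

Fix generators $g_1,\dots,g_r\notin k$ of $K$. After inverting some of them, we may assume that they are holomorphic at $p$. We first put their expansions in a normal form due to Hurwitz \cite{Hur89}. Put $\vartheta=t\,d/dt$. Each generator $g$ satisfies an equation $P(t,g,\vartheta g,\vartheta^2g,\dots)=0$ over $k$, fixed in advance, such that the partial derivatives $P_j$ with respect to the $\vartheta^jg$ do not all vanish on $g$. To get one, take an equation of least order and degree and multiply it by a power of $t$.

Let $\nu$ be the least order of the series $P_j(t,g,\dots)$, and let $p_j$ be their coefficients of $t^\nu$. Take $M>\nu$ so large that $\Lambda(X)=\sum p_j(X+M)^j$ has no positive integer root. One $M$ will do for all generators. Write $g=g_{\le M}+t^Mw$, with $w=\sum_{j\ge1}w_jt^j$. Taylor expansion of $P$ at $g_{\le M}$ and division by $t^{M+\nu}$ give
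\begin{equation}\label{eq:hurwitz}
\Lambda(\vartheta)w=t\,Q(t,w,\vartheta w,\dots),
\end{equation}
where $Q$ is a polynomial. Both $\Lambda$ and $Q$ are determined by $g_{\le M}$, and \eqref{eq:hurwitz} determines the $w_j$ recursively. So the valuation $\ord_p$ on $K$ is determined by the choice of inverses, by $M$, and by the ideal of relations over $k$ among the coefficients of the truncated generators. Hence only countably many valuations occur. It suffices to show that a valuation which occurs with $\trdeg_kF\le e-2$ occurs with probability zero.

Let $\mathbf c$ be the finite tuple of the coefficients of $g_{\le M}$, $\Lambda$ and $Q$, for all generators. Let $\Lambda_*$ be the product of the $r$ polynomials $\Lambda$, and put $\Pi_j=\prod_{i\le j}\Lambda_*(i)^{\lfloor j/i\rfloor}$. By \eqref{eq:hurwitz}, $\Lambda(j)w_j$ is a sum of products $w_{j_1}\cdots w_{j_s}$ with $j_1+\dots+j_s<j$, with coefficients linear in $\mathbf c$. For such indices, $\Lambda_*(j)\Pi_{j_1}\cdots\Pi_{j_s}$ divides $\Pi_j$ as a formal product. By induction, $\Pi_jw_j$ is a polynomial in $\mathbf c$ of degree at most $j+r\sum_i\lfloor j/i\rfloor$.

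Consequently, if $G$ is a polynomial of degree at most $d$ in the generators, then $\Pi_j$ times its coefficient of $t^j$ is a polynomial in $\mathbf c$ of degree $O(d+j\log(j+2))$. Suppose that $\trdeg_kF\le e-2$. Then $\ord_pG\ge d\log d$ imposes
\[
O\bigl(d\log d\cdot(d\log^2d)^{e-2}\bigr)=o(d^e)
\]
linear conditions over $k$. The elements $G$ span a space of dimension at least $d^e/e!$. So for large $d$ there is such an element $G_d\in K^*$. Its expected number of zeros per unit area equals its expected number of poles, which is $O(d)$. The probability that it has a zero of order at least $d\log d$ in a fixed disc is thus $O(1/\log d)$. Letting $d\to\infty$ proves the claim.

\smallskip
\textbf{Step 5.} \emph{The residue theorem.}
The field $k(A)$ is stable under $\partial$. So $y,\dots,\partial^{q-1}y$ is a transcendence basis of $K$ over $k(A)$. Let $\Omega$ be an invariant volume form on $A$, defined over $k$, and put
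\[
\omega_y=\Omega\wedge dy\wedge\dots\wedge d\partial^{q-1}y .
\]
This form spans $\bigwedge^e\Omega_{K/k}$, so its Lie derivative is $L_\partial\omega_y=\psi\,\omega_y$ for some $\psi\in K$. Put $\mathcal D=\operatorname{div}(\Omega\wedge dy)$, a canonical divisor of $Z$. We show that for almost every $h$,
\begin{equation}\label{eq:res}
\Res_p\psi\in\mathbb Z\quad\text{and}\quad\Res_p\psi\ge q\ord_ph^*\mathcal D\qquad\text{for all }p\in\bC .
\end{equation}

Both sides vanish if $\ord_p$ is trivial on $K$. Otherwise, by Claim \ref{claim:param}, we can choose linearly independent $k$-derivations $\xi_1,\dots,\xi_{e-1}$ of $F$. Let them act on $F((t))$ coefficientwise, and put $\xi_e=d/dt$. The restrictions of the $\xi_i$ to $K$ are independent over $F$. Indeed, suppose that $\sum b_i\xi_i$ kills $K$. Applying it to an element of non-zero order shows that $b_e=0$. The remaining sum kills all coefficients, so it is zero.

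The $\xi_i$ commute with $d/dt$. Hence their values on a transcendence basis of $K$ are solutions of a single linear differential system over $F((t))$. Being independent over the constants $F$, they are independent over $F((t))$. So $\mathcal W=\omega_y(\xi_1,\dots,\xi_e)$ is a non-zero Laurent series, and $\mathcal W'=\psi\mathcal W$. Thus $\Res_p\psi=\ord\mathcal W$.

Since $h(p)\in Z^{\rm sm}$, there is $y_1\in k(Z)$, regular at $h(p)$, such that $\Omega\wedge dy_1$ generates $K_Z$ there. Write $\Omega\wedge dy=\gamma\,\Omega\wedge dy_1$. Then $\omega_y=\gamma^q\omega_{y_1}$. The $\xi_i$ preserve $F[[t]]$, so $\omega_{y_1}(\xi_1,\dots,\xi_e)\in F[[t]]$. This proves \eqref{eq:res}.

By (a), for small $\varepsilon$ the connected components of the union of the closed $\varepsilon$-discs around the poles of $\psi$ have diameter less than one. Add to $\overline{\bD}_R$ the components which meet it. The resulting set has boundary of length $O(R)$, and $\psi$ is bounded on this boundary by (b). The residue theorem, \eqref{eq:res} and (a) give $h^*\mathcal D(\bD_R)\le O(R)$, uniformly for almost every $h$. Hence $\deg K_Z\le0$, contrary to \eqref{eq:pos}.
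\end{proof}

\section{Negativity along special divisors}\label{sec:neg}

\begin{prop}\label{prop:neg}
Let $\Sigma$ be a finite union of special divisors, with potential $u$. There are $c>0$ and $R_0$ with the following property. Let $(h_i)$ be a straight sequence or a sequence in $\cS$. Suppose that it converges to a curve $h$ contained in $\Sigma$, and that no $h_i$ is contained in $\Sigma$. Then
\[
\liminf_{i\to\infty}\int\chi_R\,dd^c(u\circ h_i)\ge c\qquad\text{for all }R\ge R_0 .
\]
\end{prop}

\begin{proof}
The integral is continuous at curves not contained in $\Sigma$. By a diagonal argument, it therefore suffices to treat straight sequences. We may consider each component of $\Sigma$ containing $h$ separately. We may also pull everything back by an isogeny, since $X$ remains of log general type and discs lift. So we assume that $h=\sigma\circ\ell$, where $\sigma:A\dashrightarrow V$ is a rational section whose image is dense in a component of $\Sigma$.

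Fix a non-zero rational section $\beta$ of $\sigma^*\Omega_{\cX/A}$. Choose a reduced divisor $D'\supset D$ such that, over its complement, $\sigma$ is regular, $\sigma$ is contained in $\cP$ or disjoint from it, and $\beta$ has no zero or pole.

\smallskip
\textbf{Step 1.} \emph{Coordinates along $\sigma$.}
Let $\Gamma$ be a component of $D'$, and $U$ a small neighborhood of a general point of $\Gamma$. Let $\widetilde U\to U$ be obtained by adjoining an $m_\Gamma$-th root $s$ of an equation of $\Gamma$. For suitable $m_\Gamma$, the pair $(\cX,\cP)$ extends to a stable family $\cC\to\widetilde U$, and $\sigma$ extends to a section $\tilde\sigma$. The space $\cC$ is normal, so its classifying map gives a finite map $\cC\to\widetilde U\times V$. We define a function $\xi$ as follows.
\begin{itemize}
\item If $\tilde\sigma$ is a marking, or passes through smooth unmarked points, let $\xi$ be a local equation of $\tilde\sigma$.
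\item Otherwise, over $s=0$, the section passes through a node $xx'=s^j$ or meets a marking $x=0$. Then $x\circ\tilde\sigma$ is a unit times a power of $s$. Put $\xi=x/(x\circ\tilde\sigma)-1$.
\end{itemize}
In both cases we get a holomorphic map $\widetilde U\times\{|\xi|<\varepsilon\}\to\cC$. It is locally biholomorphic off $s=0$, and it sends $\xi=0$ to $\tilde\sigma$. The form $d\xi$ generates the cotangent line at $\tilde\sigma$ of the stable family in which $\tilde\sigma$ is marked.

These charts cover $D'$ outside a Zariski closed set $J$ of codimension at least two in $A$. Off $D'$, we take for $\xi$ an equation of $\sigma$. Exceptional points now refer to $(D',J)$.

Let $p$ be non-exceptional, with $\ell(p)\in\Gamma$. Near $p$, the map $a\circ h_i$ crosses $\Gamma$ transversally at a single point $p_i\to p$. So $h_i$ lifts to a map from the $s$-disc to $\cC$. These lifts converge uniformly to $\tilde\sigma\circ\ell$, by Lemma \ref{lem:area} and finiteness. It follows that $\xi\circ h_i$ is holomorphic in $s$ and tends uniformly to zero. In the first case this is clear. In the second, $x\circ h_i$ vanishes only at $s=0$, so by Hurwitz's theorem it vanishes there to the same order as $x\circ\tilde\sigma$. The assertion then follows from the maximum principle.

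\smallskip
\textbf{Step 2.} \emph{An ample class.}
Put
\[
\Psi=\sum_\Gamma\frac{\ord_s(\beta/d\xi)}{m_\Gamma}\,\Gamma .
\]
On a curve which avoids $J$ and is not contained in $D'$, this $\mathbb Q$-divisor computes the degree of the cotangent line at $\sigma$. Every curve in $A$ has such a translate. So $\Psi$ is nef by Theorem \ref{thm:moduli}(ii). If the pointed family $(\cX,\cP,\sigma)$ is not isotrivial, then $\Psi$ is not numerically trivial, hence ample. In this case put $\Psi^+=\Psi$.

Suppose now that the family is isotrivial, with fiber $C\subset\overline C$ and distinguished point $c_0\in\overline C$. We claim that there is a component $\Gamma_0$ such that, after enlarging $J$, we have $\xi\circ h_i(p_i)=0$ for large $i$ at every non-exceptional crossing of $\Gamma_0$. We then put $\Psi^+=\Psi+\Gamma_0/m_{\Gamma_0}$, which is ample.

First suppose that the monodromy around some $\Gamma_0$ is a non-trivial automorphism of $(\overline C,c_0)$. The lift of $h_i$ is an equivariant map from the $s$-disc to $\overline C$. Its value at $0$ is a fixed point close to $c_0$, so it equals $c_0$.

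Otherwise, by purity, the family is trivial after a further isogeny. Then $V=A\times\overline C$. Let $I$ be the indeterminacy locus of the birational map $A\times\overline C\dashrightarrow\overline X$. Suppose that this map sends the generic point of every $\Gamma\times\overline C$ into $X$. Then it maps $A\times C$ into $X$ outside a set of codimension two. This gives $\bar\kappa(X)\le\bar\kappa(A\times C)=1<\dim X$, which is absurd. So for some $\Gamma_0$, the set $(\Gamma_0\times\overline C)\setminus I$ is mapped into $\partial X$. Since $h_i$ takes values in $X$, we get $h_i(p_i)\in I$. Near a general point of $\Gamma_0\times\{c_0\}$, the set $I$ is contained in $\Gamma_0\times\{c_0\}$, because $I$ has codimension at least two. This proves the claim.

\smallskip
\textbf{Step 3.} \emph{The estimate.}
Let $dP_j$ be the derivative of $P_j$ along the fibers at $\sigma$, and put
\[
\phi=\tfrac12\log\sum\|dP_j/\beta\|^2 .
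\]
This function on $A$ is a difference of two functions of the kind considered in Lemma \ref{lem:line}. In a chart of Step 1, write $P_j=\xi Q_j$. Then
\[
u=\log|\xi|+\tfrac12\log\sum\|Q_j\|^2,\qquad
\tfrac12\log\sum\|Q_j\|^2\Big|_{\xi=0}=\phi+\log|\beta/d\xi| .
\]
Compose with $h_i$ near a non-exceptional point, and average over the branches of $s$. The term $\log|\xi|$ gives a subharmonic function. At crossings of $\Gamma_0$, its mass at $p_i$ is at least $1/m_{\Gamma_0}$. The other term converges in $L^1$ to a function whose $dd^c$ is $dd^c(\phi\circ\ell)+\ell^*\Psi$. Therefore the measures
\[
\tau_i=dd^c(u\circ h_i)-dd^c(\phi\circ\ell)-\ell^*\Psi^+
\]
satisfy $\liminf\int\varphi\,d\tau_i\ge0$ for every test function $\varphi\ge0$ supported away from the exceptional points.

We also have $dd^c(u\circ h_i)\ge-m\,h_i^*\Theta$. By Lemmas \ref{lem:line} and \ref{lem:area}, the negative part of $\tau_i$ on any unit disc has mass bounded by a fixed constant as $i\to\infty$. By Lemma \ref{lem:exc}, the exceptional points in $\overline{\bD}_R$ are covered by $o(R^2)$ unit discs. Hence $\liminf_i\int\chi_R\,d\tau_i\ge-o(1)$ as $R\to\infty$, uniformly in the sequence.

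Finally, the invariant form representing $\Psi^+$ is at least $2c\,\omega_A$ for some $c>0$. By Lemma \ref{lem:line},
\[
\int\chi_R\bigl(dd^c(\phi\circ\ell)+\ell^*\Psi^+\bigr)\ge2c-O(R^{-2}).
\]
The proposition follows.
\end{proof}

The next lemma will show that a limit curve cannot come very close to $\Sigma$ without lying in it.

\begin{lem}\label{lem:pot}
Let $c,C,M>0$. Let $w_i\le0$ be smooth functions on $\bC$ with $\Delta w_i\ge-C$ everywhere and $\Delta w_i\ge c$ on $\{w_i<-M\}$. Then $w_i$ does not tend to $-\infty$ locally uniformly.
\end{lem}

\begin{proof}
Suppose that it does. By continuity there are $r_i\to\infty$ with $\max_{|z|\le r_i}w_i=-r_i^2$. Put $U_i(z)=r_i^{-2}w_i(r_iz)$. The functions $U_i+C|z|^2/4$ are subharmonic and locally bounded above, and they do not tend to $-\infty$ locally uniformly. So a subsequence of $(U_i)$ converges in $L^1_{\rm loc}$ to a function $U\le0$ such that $U+C|z|^2/4$ is subharmonic. We have $U\le-1$ on $\bD_1$. By Hartogs' lemma, $\Delta U\ge c$ on the open set $\{U<0\}$. Hence the negative part of $\Delta U$ is absolutely continuous and is carried by $\{U=0\}$.

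Let $z_0$ be a density point of the closed set $\{U=0\}$. The functions $\varepsilon^{-2}U(z_0+\varepsilon z)$ are non-positive, vanish at $0$, and have Laplacian at least $-C$. So they are relatively compact in $L^1_{\rm loc}$. As $\varepsilon\to0$ they tend to zero in measure, hence in $L^1_{\rm loc}$. Thus the measure $\Delta U$ has density zero at $z_0$. This is a form of Grishin's lemma, and it shows that the negative part of $\Delta U$ vanishes. So $U$ is subharmonic and bounded above on $\bC$, hence constant. This contradicts $\Delta U\ge c$ on $\bD_1$.
\end{proof}

\begin{prop}\label{prop:fin}
There is a finite union of special divisors which contains every curve of $\cS$.
\end{prop}

\begin{proof}
Let $\Sigma$ be a special divisor, and let $\cS_\Sigma\subset\cS$ be the set of curves contained in it. We show that $\cS_\Sigma$ is open. Take $u$, $c$ and $R_0$ as in Proposition \ref{prop:neg}. For $h\in\cS\setminus\cS_\Sigma$, put $w_h=\chi_{R_0}*(u\circ h)\le0$. By Lemma \ref{lem:area}, $\Delta w_h$ is bounded below independently of $h$.

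If $w_{h_i}(0)\to-\infty$, every limit of $(h_i)$ lies in $\cS_\Sigma$. By Proposition \ref{prop:neg}, compactness and translation invariance, there is therefore $M$ such that $\Delta w_h\ge c$ on $\{w_h<-M\}$ for all $h$. On the other hand, if $h_i\notin\cS_\Sigma$ converged to a curve of $\cS_\Sigma$, then $w_{h_i}$ would tend to $-\infty$ locally uniformly. Lemma \ref{lem:pot} excludes this, so $\cS_\Sigma$ is open.

The complement in $\cS$ of the union of all $\cS_\Sigma$ is compact and invariant. By Proposition \ref{prop:min} it contains no minimal set, so it is empty. By compactness, finitely many $\cS_\Sigma$ cover $\cS$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:proof}

We may assume that $\dim a(X)=\dim X-1$. Indeed, if $\dim a(X)=\dim X$, we apply that case to the product of $X$ with a curve of genus two, and restrict to a general slice.

If $W=A$, let $\Sigma$ be given by Proposition \ref{prop:fin}, with potential $u$. Otherwise there is no straight sequence, and we put $\Sigma=\emptyset$ and $u=0$. Let
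\[
\Xi=\overline X\setminus(X^\circ\setminus\Sigma).
\]
Let $f:Y\to\overline X$ satisfy $f(Y)\not\subset\Xi$. It induces holomorphic maps $f_V:Y\to V$ and $f_A:Y\to A$. Put
\[
E=f^{-1}(\partial X),\qquad N(r)=\Nram(r)+\overline N_f(r,\partial X).
\]
In this section, $C$ denotes constants independent of $f$ and $\pi$.

\smallskip
\textbf{Step 1.} \emph{Two metrics on $Y$.}
Let $\rho$ be the Poincar\'e metric of $Y\setminus(E\cup f_A^{-1}D)$. Put $\nu=\rho^2/2\pi$ and $\alpha=f_A^*\omega_A$, and write $S(r)=O(\log^+T(r,\nu)+\log r)$. By Lemma \ref{lem:schwarz} we have $f_V^*\Theta+\alpha\le C\nu$. The birational map $V\dashrightarrow\overline X$ is regular on $X^\circ$, and $f$ meets $X^\circ$. So the first main theorem gives
\begin{equation}\label{eq:Tf}
T_f(r)\le C\,T(r,\nu)+O(\log r).
\end{equation}
The metric $\lambda_0=\|s_D\circ f_A\|\,\rho$ satisfies $dd^c\log\lambda_0\ge\nu-\alpha-[E]$. By Lemma \ref{lem:curv},
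\begin{equation}\label{eq:nu}
T(r,\nu)\le T(r,\alpha)+N(r)+S(r)\ \| .
\end{equation}
If $f_A$ is constant, \eqref{eq:smt} follows. So assume that it is not.

Choose $\varepsilon_0>0$, independent of $f$, with $\varepsilon_0\,dd^c(u\circ f_V)\ge-\nu$. Put $\lambda=e^{\varepsilon_0u\circ f_V}\lambda_0\le\rho$. Then
\[
\tau=dd^c\log\lambda+\alpha+[E]
\]
is a positive measure. Lemma \ref{lem:curv} gives
\begin{equation}\label{eq:tau}
T(r,\tau)\le T(r,\alpha)+N(r)+S(r)\ \| .
\end{equation}
We shall see that $\tau$ exceeds $\alpha$ by a definite factor where $f_A$ is nearly linear.

\smallskip
\textbf{Step 2.} \emph{The measure $\tau$ along straight sequences.}
Consider maps $f_i:Y_i\to\overline X$ as above, with their associated objects. Let $\iota_i:\bD_{R_i}\to Y_i\setminus E_i$ be immersions such that $h_i=f_i\circ\iota_i$ is straight. We claim that there are $c_1>0$ and $R_*$, independent of the sequence, with
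\begin{equation}\label{eq:gain}
\liminf_{i\to\infty}\int\chi_R\,d\iota_i^*\tau_i\ge1+3c_1\qquad(R\ge R_*).
\end{equation}
Indeed, $\iota_i^*\alpha_i\to|dz|^2$. On each compact set, for large $i$, the density of $\iota_i^*\rho_i$ is bounded below by a fixed positive constant, by Lemma \ref{lem:schwarz}. It is at most $2/\min(1,d)$, where $d$ is the distance to $(a\circ h_i)^{-1}D$. Together with Lemma \ref{lem:line}, this bounds the upper limit of the $L^1$ norms of $\log\iota_i^*\lambda_{0,i}$ on each unit disc by a fixed constant. So $\lambda_0$ contributes $O(R^{-2})$ to the integral. By Propositions \ref{prop:fin} and \ref{prop:neg}, the term involving $u$ contributes at least $\varepsilon_0c$. This proves \eqref{eq:gain}.

\smallskip
\textbf{Step 3.} \emph{Good points.}
Let $\eta_1,\dots,\eta_N$ be the pull-backs by $f_A$ of an orthonormal basis of invariant one-forms. Put $\alpha_j=|\eta_j|^2$, so that $\alpha=\sum\alpha_j$. The ratios $\theta_j=\alpha_j/\alpha$ extend continuously to $Y$. Put $\kappa=\frac12dd^c\log\sum|\eta_j|^2\ge0$. By Lemma \ref{lem:curv},
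\begin{equation}\label{eq:kappa}
T(r,\kappa)\le\Nram(r)+S(r)\ \| .
\end{equation}
Fix $\varepsilon_1>0$ with $(1+2c_1)(1-N\varepsilon_1)\ge1+c_1$. Let $L>R_*$, and let $j$ be an index with $\eta_j\not\equiv0$. Call $x$ \emph{good} if it is flat for $(\eta_j,E,L)$ and satisfies
\[
\theta_j(x)\ge\varepsilon_1,\qquad\iota_x^*\kappa(\bD_L)\le1/L .
\]
We claim that $L$ can be chosen, independently of $f$ and $\pi$, so that all good points satisfy
\begin{equation}\label{eq:good}
\int\chi_{R_*}\,d\iota_x^*(\theta_j\tau)\ge1+2c_1 .
\end{equation}

Suppose not, and take a sequence of counterexamples with $L\to\infty$. The derivatives $(f_A\circ\iota_x)'$ take values in $\bC^N$. Their $j$-th coordinate is $1$, and their norm at the origin is at most $\varepsilon_1^{-1/2}$. Their projections to $\bP^{N-1}$ have area tending to zero. So a subsequence of the derivatives converges locally uniformly to a constant vector $v$ with $|v|\ge1$, and $\theta_j\circ\iota_x\to|v|^{-2}$. The maps $z\mapsto f(\iota_x(z/|v|))$ form a straight sequence. Since $|v|^{-2}\chi_{R_*}(z/|v|)=\chi_{|v|R_*}(z)$, this contradicts \eqref{eq:gain}. We fix such an $L$.

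\smallskip
\textbf{Step 4.} \emph{Counting.}
Let $G_j(t)$ be the set of good points with $\iota_x(\bD_L)\subset Y(t)$. By \eqref{eq:good} and Lemma \ref{lem:flat}(iii),
\begin{equation}\label{eq:count}
(1+2c_1)\,\alpha_j(G_j(t))\le\int_{Y(t)}\theta_j\,d\tau .
\end{equation}
Every other point of $Y(t)$ belongs to one of the following four sets.
\begin{itemize}
\item The points which are not flat. These are estimated by Lemma \ref{lem:flat}(i).
\item The points with $\theta_j<\varepsilon_1$. Their $\alpha_j$-measure is at most $\varepsilon_1\alpha(Y(t))$.
\item The flat points with $\iota_x(\bD_L)\subset Y(t)$ and $\iota_x^*\kappa(\bD_L)>1/L$. By Lemma \ref{lem:flat}(iii), their measure is at most $\pi L^3\kappa(Y(t))$.
\item The flat points for which $\iota_x(\bD_L)$ meets $\partial Y(t)$. A level set of the harmonic function $\log|\pi\circ\iota_x|$ has no compact component, so $\iota_x^{-1}\partial Y(t)$ has length at least $L$ in $\bD_{2L}$. By Lemma \ref{lem:flat}(iii), their measure is at most $4\pi L\,l(t)$.
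\end{itemize}
Sum \eqref{eq:count} over $j$ and integrate against $dt/t$. With Lemma \ref{lem:flat}(i), (ii) and \eqref{eq:kappa}, we obtain
\[
(1+c_1)T(r,\alpha)\le T(r,\tau)+\tfrac{c_1}2T(r,\alpha)+C\,N(r)+S(r)\ \| .
\]
By \eqref{eq:tau}, it follows that $T(r,\alpha)\le C\,N(r)+S(r)\ \|$. We insert this in \eqref{eq:nu} and absorb the term $\log^+T(r,\nu)$. This gives $T(r,\nu)\le C\,N(r)+O(\log r)\ \|$, and \eqref{eq:Tf} yields \eqref{eq:smt}.

Finally, suppose that $f(Y)\subset X$ and that \eqref{eq:small} holds. Then \eqref{eq:smt} gives $T_f(r)=O(\log r)\ \|$, and hence $\Nram(r)=O(\log r)\ \|$. These two estimates imply that $f$ extends over $\infty$, by \cite[Lemma 4.2]{CDY25}. \qed

\begin{rem}\label{rem:open}
The simplicity of $A$ is used above all to ensure that every limit line is Zariski dense. This gives the uniformity in Lemma \ref{lem:line}, and it forces a degenerate limit curve to fill a divisor of $V$. For other abelian varieties it can fail even when $f_A$ is Zariski dense. For example, the map to a product of two elliptic curves induced by $z\mapsto(e^z,e^{-z})$ has most of its area near the two factors. Limit curves over these may lie in subvarieties of codimension two, over which the family can degenerate. We have no analogue of Proposition \ref{prop:neg} there. If $A$ has a toric part, a further difficulty appears: lines can have mean area zero, so that \eqref{eq:pos} fails. Note also that our constant $C$ comes from compactness arguments and is not effective.
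\end{rem}

\end{document}
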